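\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\Mbar}{\overline{\mathcal M}}

\title{The Burau Representation and the Signature of Surface Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At an 18th root of unity, the Burau representation of the 4-strand braid group is the holonomy of a compact complex hyperbolic orbifold, one of Thurston's spaces of polyhedra. From this orbifold we build surface bundles over surfaces, in every large fiber genus, whose ratio of signature to Euler characteristic exceeds $5/18-\epsilon$. The largest ratio previously known was $2/9$. We also show that Vojta's canonical class inequality holds with an extra factor of $63/64$, while the same orbifold rules out any factor below $5/6$. In particular every Kodaira fibration has slope at most $3-1/64$, which answers a question of LeBrun.
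\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about how large the signature of a surface bundle can be. By a \emph{surface bundle} we mean a smooth oriented fiber bundle $E$ whose fiber and base are closed surfaces of genus at least 2. Its signature $\sigma(E)$ and Euler characteristic $\chi(E)$ are compared through the \emph{slope}
\[
\nu(E)=2+\frac{3\sigma(E)}{\chi(E)}.
\]
If the projection is a non-isotrivial holomorphic map, then $E$ is a \emph{Kodaira fibration} and $\nu(E)=c_1^2/c_2$. Two questions have framed the subject. Can the slope $8/3$ of Catanese and Rollenske \cite{CR} be exceeded? And, as LeBrun asked (see \cite{LeBrun} and the introduction of \cite{CR}), are the slopes of Kodaira fibrations bounded away from the value 3 of a ball quotient?

Dlugie \cite{Dlugie} develops the observation that certain specializations of the Burau representation are the holonomies of Thurston's complex hyperbolic orbifolds of cone metrics \cite{Thurston}. Dlugie uses the orbifold structure to compute kernels. One of these orbifolds also appears in our construction, which answers the first question for smooth bundles.

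\begin{theorem}[Surface bundles of large slope]\label{thm:main}
For every $\epsilon>0$ and every sufficiently large $f$, there is a surface bundle $E$ with fiber genus $f$ such that
\[
\sigma(E)>\left(\frac{5}{18}-\epsilon\right)\chi(E).
\]
In particular, the supremum of the slopes of surface bundles is at least $17/6$.
\end{theorem}

The orbifold in question has a manifold cover $X$ of slope 3 that fibers over a curve, but with singular fibers. We replace the fibers of $X$ by covers in which the nodes are scarce, and then trade the remaining nodes for extra handles in the base.

Theorem \ref{thm:main} bears on the minimal genus problem \cite[Problem 2.18]{Kirby}. Let $h_f(n)$ be the least base genus of a surface bundle with fiber genus $f$ and signature $4n$. The limit $G_f=\lim_n h_f(n)/n$ exists \cite{EKKOS}.

\begin{corollary}[The minimal genus problem]\label{cor:genus}
We have $\limsup_{f\to\infty}(f-1)G_f\leq 18/5$.
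\end{corollary}

For comparison, slope $8/3$ corresponds to $(f-1)G_f\leq 9/2$, and Kotschick's inequality \cite{Kotschick} gives $(f-1)G_f\geq2$.

Our second theorem concerns holomorphic families, where singular fibers are allowed. The terminology is recalled at the start of Section \ref{sec:ball}.

\begin{theorem}[A uniform canonical class inequality]\label{thm:vojta}
Let $Y\to B$ be a non-isotrivial stable family of curves of genus $g\geq2$, with $s$ singular fibers, over a curve of genus $b$. Then
\[
\omega_{Y/B}^2\leq\frac{63}{64}\,(2g-2)(2b-2+s).
\]
The constant $63/64$ cannot be replaced by any number smaller than $5/6$.
\end{theorem}

The case $s=0$ answers LeBrun's question.

\begin{corollary}[Slopes of Kodaira fibrations]\label{cor:lebrun}
Every Kodaira fibration satisfies $c_1^2\leq(3-\frac1{64})\,c_2$.
\end{corollary}

The surface $X$ is used for Theorem \ref{thm:main} and the last sentence of Theorem \ref{thm:vojta}. The inequality in Theorem \ref{thm:vojta} has a separate, analytic proof. We do not determine the supremum of the slopes in either category, and we do not produce a \emph{holomorphic} bundle of slope greater than $8/3$.

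\subsection*{Some history and context.}
The first surface bundles of nonzero signature are due to Kodaira \cite{Kodaira} and Atiyah \cite{Atiyah}. The examples known before 2009 had slope at most $7/3$. Catanese and Rollenske \cite{CR} reached $8/3$, that is $\sigma=\frac29\chi$. As far as we know, this has remained the largest value for smooth bundles as well as for holomorphic ones. In the other direction, Kotschick proved $2|\sigma|\leq\chi$ for all surface bundles \cite{Kotschick}, and a preprint of Hamenst\"adt \cite{Hamenstadt} gives $3|\sigma|\leq\chi$.

Vojta \cite{Vojta} proved the inequality of Theorem \ref{thm:vojta} with constant 1. Liu \cite{Liu} derived it from the Schwarz lemma and Wolpert's curvature formula \cite{Wolpert86}, and showed that it is strict. So no Kodaira fibration has slope 3. We follow Liu's method, and the new ingredient is a gap in the curvature estimate that does not depend on the genus. We obtain it from the first two spectral identities of the ``bootstrap'' for hyperbolic surfaces, due to Kravchuk, Maz\'a\v c and Pal \cite{KMP} and to Bonifacio \cite{Bonifacio}.

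Thurston's orbifolds are those of Deligne and Mostow \cite{DM}, and their relation to the Burau representation also appears in \cite{McMullen}. Fibrations of ball quotients like the one used here go back to Livn\'e \cite{Livne}. The idea of removing singular fibers by writing their monodromy as a product of commutators comes from Endo, Korkmaz, Kotschick, Ozbagci and Stipsicz \cite{EKKOS}. What we add is that, after passing to suitable covers of the fiber, this removal costs almost nothing.

\subsection*{Organization of the paper.}
\begin{itemize}
\item Section \ref{sec:ball} constructs the fibered ball quotient $X$ and computes its invariants.
\item Section \ref{sec:unwrap} passes to covers of the fibers of $X$ with few nodes.
\item Section \ref{sec:cap} removes the singular fibers and proves Theorem \ref{thm:main} and Corollary \ref{cor:genus}.
\item Section \ref{sec:kodaira} proves Theorem \ref{thm:vojta} and Corollary \ref{cor:lebrun}.
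\item Section \ref{sec:future} lists what these methods leave open.
\end{itemize}

\section{A Ball Quotient from the Burau Representation}\label{sec:ball}

In this section we fix notation for families of curves, and then extract one such family from a space of polyhedra.

A \emph{stable family} $Y\to B$ is a flat family of stable curves of genus $g\geq2$ over a smooth projective curve of genus $b$, with smooth general fiber. Near a node of a fiber, $Y$ has an equation $xy=u^m$, where $u$ is a coordinate on $B$. We call $m$ the \emph{thickness} of the node. The monodromy around a singular fiber is the product of the Dehn twists about its vanishing cycles, each raised to the corresponding thickness. The vanishing cycles are disjoint essential simple closed curves.

\begin{definition}
For a stable family with $s$ singular fibers, let $\delta(Y)$ be the sum of the thicknesses of all the nodes, and put
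\[
\kappa(Y)=\omega_{Y/B}^2,\qquad e(Y)=(2g-2)(2b-2+s).
\]
\end{definition}

The minimal resolution $\widetilde Y$ of $Y$ has Chern numbers
\begin{equation}\label{eq:chern}
c_1^2=\kappa(Y)+2(2g-2)(2b-2),\qquad c_2=\delta(Y)+(2g-2)(2b-2).
\end{equation}
The signature theorem therefore gives
\begin{equation}\label{eq:signature}
3\sigma(\widetilde Y)=c_1^2-2c_2=\kappa(Y)-2\delta(Y).
\end{equation}
Suppose $B'\to B$ has degree $n$ and is unramified away from the singular values. Pulling back to $B'$ then multiplies each of $\kappa$, $\delta$ and $e$ by $n$. We will also use Arakelov's theorem \cite{Arakelov} that $\omega_{Y/B}$ is nef.

\subsection{The orbifold}
Consider Euclidean cone metrics on the sphere with five labeled cone points of curvatures $\vec k=(k_1,\dots,k_5)$. Their moduli space is $\mathcal M_{0,5}$, and it carries a complex hyperbolic metric. Let $D_{ij}\subset\Mbar_{0,5}$ be the boundary divisor on which the points $i$ and $j$ collide.

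\begin{lemma}[\cite{DM}, {\cite[Theorem 0.2]{Thurston}}]\label{lem:orbifold}
Suppose that $2\pi-k_i-k_j=2\pi/m_{ij}$ with $m_{ij}$ a positive integer, for all $i\neq j$. Then the holonomy group $\Gamma<\operatorname{PU}(1,2)$ is a cocompact lattice, and $\CH^2/\Gamma\cong\Mbar_{0,5}$. The quotient map is ramified to order $m_{ij}$ along $D_{ij}$ and along no other divisor.
\end{lemma}

Since the $D_{ij}$ cross normally, the quotient map has the local form $(x,y)\mapsto(x^a,y^c)$, where the exponents are the orders along the two coordinate axes. From now on we take
\[
\vec k=2\pi(4,4,4,4,2)/9,\qquad\text{so that}\quad m_{ij}=9\ \text{ and }\ m_{i5}=3\quad(i,j\leq4).
\]
This is the case $(n,d)=(4,18)$ of \cite{Dlugie}. There it is shown that $\Gamma$ is the image in $\operatorname{PGL}_3(\mathbb C)$ of the pure braid group on four strands, under the reduced Burau representation at $t=-e^{\pi i/9}$.

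\subsection{The fibration}
Forgetting the fifth point gives a map $\Mbar_{0,5}\to\Mbar_{0,4}=\mathbb P^1$. It has four disjoint sections $D_{i5}$, and three singular fibers $D_{ij}\cup D_{kl}$ with $\{i,j,k,l\}=\{1,2,3,4\}$. Each singular fiber has one node, which the sections avoid.

\begin{proposition}\label{prop:X}
There is a stable family $X\to B$ with at least two singular fibers, and with a section that avoids the nodes, such that
\[
\kappa(X):e(X):\delta(X)=15:18:1.
\]
\end{proposition}

\begin{proof}
Let $\mathbb H^2\to\mathbb P^1$ be the quotient by the $(9,9,9)$ triangle group $T$, branched over the three singular values of the forgetful map. The composite $\CH^2\to\Mbar_{0,5}\to\mathbb P^1$ has multiplicity 9 along every divisor lying over these values, so it lifts locally to $\mathbb H^2$. Since $\CH^2$ is simply connected, it lifts to a holomorphic map $\CH^2\to\mathbb H^2$. The lift is equivariant for a homomorphism $\Gamma\to T$.

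By Selberg's lemma, there is a torsion-free subgroup $\Gamma_0<\Gamma$ of finite index whose image $T_0<T$ is torsion-free. We get a nonconstant holomorphic map
\[
X=\CH^2/\Gamma_0\longrightarrow B=\mathbb H^2/T_0.
\]
As $X$ is compact, so is $B$.

Over a node of a forgetful fiber, the map to $\mathbb P^1$ is $(x,y)\mapsto x^9y^9$ in suitable coordinates, so the map to $B$ is $(x,y)\mapsto xy$. At every other point the map to $B$ is a submersion, because the $D_{i5}$ are sections. The fibers are thus reduced and nodal. It follows that the Stein factorization of $X\to B$ is unramified over $B$. It is then trivial, since $\pi_1X\to\pi_1B$ is onto. So the fibers are connected, and they are stable because $K_X$ is ample.

Let $n$ be the degree of $B\to\mathbb P^1$, and let $N$ be the degree of a smooth fiber of $X$ over the corresponding forgetful fiber. The first map has ramification index 9 at all points over three values. The second has index 3 at all points over four values. Hence
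\[
2b-2=\tfrac23n,\qquad s=\tfrac13n,\qquad 2g-2=\tfrac23N,\qquad e(X)=\tfrac23nN.
\]
Here $s\geq3$, since $9$ divides $n$. The map $X\to\Mbar_{0,5}$ has degree $nN$, and it has local degree 81 over each of the three nodes. Hence $\delta(X)=nN/27$.

Now we use the complex hyperbolic structure. Hirzebruch proportionality gives $c_1^2(X)=3c_2(X)$, so by \eqref{eq:chern},
\[
\kappa(X)=(2g-2)(2b-2)+3\delta(X)=\left(\tfrac49+\tfrac19\right)nN=\tfrac59nN.
\]
These three numbers are in the ratio $15:18:1$.

Finally, a component $P$ of the preimage of $D_{15}$ avoids the nodes and is unramified over $B$. Pulling the family back along $P\to B$ produces a section and does not change the ratios.
\end{proof}

\begin{remark}
The computation can be checked on $\Mbar_{0,5}$, where the orbifold canonical class $K+\frac23\sum D_{i5}+\frac89\sum_{i,j\leq4}D_{ij}$ has square $13/9$. This agrees with $c_1^2(X)=\frac{13}{9}nN$. For the even entries $d=8,10,12,18$ in the 4-strand part of Dlugie's table, the argument above gives $\kappa/e=1-3/d$. This is largest for $d=18$.
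\end{remark}

\section{Unwrapping the Vanishing Cycles}\label{sec:unwrap}

Here we make $\delta$ small compared with $e$, while nearly preserving $\kappa/e$. We begin with covers of a single fiber.

\begin{lemma}\label{lem:fiber}
Let $F$ be a closed surface of genus $g\geq2$, let $p\in F$, and let $\ell\geq2$. There is a constant $C$ such that, for every sufficiently large $f$, there is a connected cover $F'\to F$ of genus $f$, branched at most over $p$, with the following properties.
\begin{enumerate}
\item Its degree $N$ satisfies $0\leq(2f-2)-N(2g-2)\leq C$.
\item If $c\subset F\setminus\{p\}$ is a simple closed curve that is essential in $F$, then every component of the preimage of $c$ is nonseparating and covers $c$ with degree at least $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
In any finite branched cover, a component of the preimage of a nonseparating curve is nonseparating. Indeed, its homology class pushes forward to a nonzero class.

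Suppose $c$ is essential and separating. There is an unbranched double cover of $F$ that is connected over both sides of $c$, and in it $c$ has two lifts, both nonseparating. So in the mod 2 homology cover $F_0$ of $F$, all components over all essential simple closed curves are nonseparating.

Let $F_1$ be the mod $\ell$ homology cover of $F_0$. Components over nonseparating curves of $F_0$ have degree $\ell$. Thus (2) holds for $F_1$, and hence for every cover of $F_1$ branched only over a lift of $p$.

Let $g_1$ be the genus of $F_1$, and write $f-1=N_1(g_1-1)+r$ with $0\leq r<g_1-1$. For large $f$ we have $N_1\geq2r+1$. Choose a $(2r+1)$-cycle $\gamma$ in the symmetric group on $N_1$ letters. It is conjugate to its square, so $\gamma=[\alpha,\gamma]$ for some permutation $\alpha$.

Now represent the standard generators of the fundamental group of $F_1$, punctured at a lift of $p$, as follows. The first pair goes to $(\alpha,\gamma)$, the second pair goes to an $N_1$-cycle and the identity, and all other generators go to the identity. This defines a connected cover $F'\to F_1$ with total ramification $2r$. Its genus is $f$ by Riemann--Hurwitz, and (1) holds with $C=2g_1$.
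\end{proof}

Next we spread this cover over the whole family. The local analysis is the usual one for admissible covers \cite{HM}.

\begin{proposition}\label{prop:cover}
Let $X\to B$ be as in Proposition \ref{prop:X}, with section $P$ and smooth fiber $F$ of genus $g$. Let $F'\to F$ be a cover as in Lemma \ref{lem:fiber}, with $p=P\cap F$. Then there are an integer $n\geq1$ and a stable family $Y\to B'$ of genus $f$ such that
\[
\kappa(Y)\geq nN\kappa(X),\qquad \delta(Y)\leq\frac{nN}{\ell^2}\,\delta(X),\qquad e(Y)=n\,\frac{2f-2}{2g-2}\,e(X).
\]
The family $Y$ has at least two singular fibers, and all of its vanishing cycles are nonseparating.
\end{proposition}

\begin{proof}
Let $B^\circ\subset B$ be the complement of the singular values, and let $X^\circ$ be its preimage. The sequence
\[
1\to\pi_1(F\setminus\{p\})\to\pi_1(X^\circ\setminus P)\to\pi_1(B^\circ)\to1
\]
splits, because $\pi_1(B^\circ)$ is free. Let $H<\pi_1(F\setminus\{p\})$ be the subgroup of index $N$ that defines $F'$. There are only finitely many subgroups of index $N$, so a subgroup $\Lambda<\pi_1(B^\circ)$ of finite index normalizes $H$. Let $B_1^\circ\to B^\circ$ be the cover given by $\Lambda$. The subgroup $H\rtimes\Lambda$ defines a cover of degree $N$ of the pullback of $X^\circ\setminus P$ to $B_1^\circ$, and this restricts to the given cover on the fiber.

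Pull back further to the mod $N!$ homology cover of $B_1^\circ$, and let $B'$ be the compactification of the new base. Since $B_1^\circ$ has at least two punctures, every puncture is unwrapped $N!$ times. Let $n$ be the degree of $B'\to B$, and put $X'=X\times_BB'$. Our cover extends uniquely to a finite map $\pi\colon Y\to X'$ with $Y$ normal.

We describe $\pi$ locally. Near a point of $X'$ that is not a node, take coordinates $(u,z)$, where $u$ is a coordinate on $B'$ and the section, if present, is $z=0$. The monodromy of the cover around a singular fiber $u=0$ is the $N!$-th power of a permutation of $N$ letters, so it is trivial. Thus $\pi$ is locally a disjoint union of maps $(u,z)\mapsto(u,z^a)$, and $a=1$ away from the section.

Near a node $xy=u^m$ of $X'$, the cover is therefore unramified outside the node itself. The link of the node has fundamental group $\mathbb Z/m$, generated by the vanishing cycle. So each local component of $Y$ has the form
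\[
x'y'=u^{m/a},\qquad x=(x')^a,\quad y=(y')^a,
\]
where $a$ is the degree of the corresponding curve over the vanishing cycle.

It follows that $Y\to B'$ is a family of nodal curves, singular exactly over the singular values of $X'$. This gives the formula for $e(Y)$. It also follows that
\[
\omega_{Y/B'}=\pi^*\omega_{X'/B'}+R,
\]
where $R$ is an effective divisor lying over the section. In particular $\omega_{Y/B'}$ is ample on fibers, so the family is stable. Both relative dualizing sheaves are nef, and hence
\[
\kappa(Y)-nN\kappa(X)=R\cdot\left(\omega_{Y/B'}+\pi^*\omega_{X'/B'}\right)\geq0.
\]

On every smooth fiber, $\pi$ is topologically equivalent to $F'\to F$. So Lemma \ref{lem:fiber}(2) applies to all vanishing cycles of $X'$, and the vanishing cycles of $Y$ are nonseparating. Moreover, every degree $a$ at a node is at least $\ell$. Over a node of thickness $m$ there are then at most $N/\ell$ nodes, each of thickness at most $m/\ell$. Summing over the nodes gives $\delta(Y)\leq N\delta(X')/\ell^2$, and $\delta(X')=n\delta(X)$.
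\end{proof}

\section{Trading Singular Fibers for Handles}\label{sec:cap}

In this section we turn a stable family into a smooth surface bundle, at a cost controlled by $\delta$. We then prove Theorem \ref{thm:main}.

Let $\Mod_f$ be the mapping class group of the closed surface of genus $f\geq3$. This group is perfect. The \emph{stable commutator length} of $w\in\Mod_f$ is $\scl(w)=\lim_k\operatorname{cl}(w^k)/k$, where $\operatorname{cl}$ counts the least number of commutators in a factorization. Bavard's theorem \cite{Bavard} says that $\scl(w)$ is the supremum of $|\phi(w)|/2D(\phi)$ over nonzero homogeneous quasimorphisms $\phi$, where $D(\phi)$ is the defect.

We need the known fact that Dehn twists have stable commutator length $O(1/f)$. A slightly sharper bound than the following is in \cite{CMS}. We include the short argument.

\begin{lemma}\label{lem:scl}
If $w\in\Mod_f$ is a product of $m$ commuting Dehn twists about nonseparating curves, with repetitions allowed, then $\scl(w)\leq m/(4f+2)$.
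\end{lemma}

\begin{proof}
A homogeneous quasimorphism $\phi$ is constant on conjugacy classes, is additive on commuting elements, and vanishes on torsion. In particular it takes a single value $\tau$ on all nonseparating twists.

Let $t_1,\dots,t_{2f+1}$ be the twists about a chain of curves. Put $a=t_1t_3\cdots t_{2f+1}$ and $c=t_2t_4\cdots t_{2f}$. The element $ac$ is conjugate to $t_1t_2\cdots t_{2f+1}$, which has finite order by the chain relation. So
\[
(2f+1)|\tau|=|\phi(a)+\phi(c)-\phi(ac)|\leq D(\phi).
\]
Since $\phi(w)=m\tau$, Bavard's theorem gives the result.
\end{proof}

\begin{proposition}\label{prop:cap}
Let $Y\to B$ be a stable family of genus $f\geq3$ with $s\geq2$ singular fibers. Write $\kappa,\delta,e$ for its invariants. Suppose that all vanishing cycles are nonseparating and that $\kappa>5\delta$. Then for every $\eta>0$ there is a surface bundle $E$ with fiber genus $f$ such that
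\[
\frac{\sigma(E)}{\chi(E)}>\frac{\kappa-5\delta}{3(e+\delta)}-\eta.
\]
\end{proposition}

\begin{proof}
Let $w_1,\dots,w_s$ be the monodromies around the singular fibers. Each $w_i$ is a product of $\delta_i$ commuting nonseparating twists, where $\sum\delta_i=\delta$.

Let $k>s$ be a prime. Sending the loops around the singular values to $1,\dots,1,1-s\in\mathbb Z/k$ defines a cyclic cover of $B$ that is totally ramified at each of them. Let $Y_k$ be the pulled back family. It has $s$ singular fibers, with monodromies $w_i^k$, and its invariants are $k\kappa$, $k\delta$ and $ke$.

Remove a small open disk around each singular value, and let $Y_k^\circ$ be the resulting bundle over a compact surface with boundary. A neighborhood of a fiber in the resolution $\widetilde Y_k$ has negative semidefinite intersection form, by Zariski's lemma. So Novikov additivity and \eqref{eq:signature} give
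\[
\sigma(Y_k^\circ)\geq\sigma(\widetilde Y_k)=\tfrac13k(\kappa-2\delta).
\]
We also have $\chi(Y_k^\circ)=ke$.

By Lemma \ref{lem:scl}, the element $w_i^k$ is a product of $h_i$ commutators, where
\[
h_i\leq\frac{k\delta_i}{4f+2}+o(k)\qquad\text{as }k\to\infty.
\]
Hence the $i$-th boundary component of $Y_k^\circ$ can be filled by a bundle $Z_i$ over a surface of genus $h_i$ with one boundary circle. That surface retracts to a bouquet of $2h_i$ circles, so the Leray spectral sequence gives
\[
|\sigma(Z_i)|\leq b_2(Z_i)\leq 4fh_i+1.
\]
Its Euler characteristic is $\chi(Z_i)=(2f-2)(2h_i-1)$.

Let $E_k$ be the closed bundle obtained by gluing in all of the $Z_i$. Then
\begin{align*}
\sigma(E_k)&\geq\tfrac13k(\kappa-2\delta)-\sum_i(4fh_i+1)\geq\tfrac13k(\kappa-5\delta)-o(k),\\
\chi(E_k)&=ke+(2f-2)\sum_i(2h_i-1)\leq k(e+\delta)+o(k).
\end{align*}
The base of $E_k$ has genus at least 2 when $k$ is large. Taking $k$ large enough finishes the proof.
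\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be the family of Proposition \ref{prop:X}, with fiber genus $g$, and fix $\ell\geq2$. For each large $f$, Lemma \ref{lem:fiber} and Proposition \ref{prop:cover} give a stable family $Y$ of genus $f$. Put
\[
M=nN\delta(X),\qquad\theta=\frac{2f-2}{N(2g-2)}.
\]
Then the invariants of $Y$ satisfy
\[
\kappa(Y)\geq15M,\qquad\delta(Y)\leq M/\ell^2,\qquad e(Y)=18\theta M.
\]
In particular $\kappa(Y)>5\delta(Y)$, so Proposition \ref{prop:cap} applies. For every $\eta>0$ it gives a surface bundle $E$ with fiber genus $f$ and
\[
\frac{\sigma(E)}{\chi(E)}>\frac{15-5\ell^{-2}}{3\,(18\theta+\ell^{-2})}-\eta.
\]
By Lemma \ref{lem:fiber}(1), we have $\theta\to1$ as $f\to\infty$ with $\ell$ fixed. Choose first $\ell$ large, then $f$ large, and then $\eta$ small. The right side then exceeds $15/54-\epsilon=5/18-\epsilon$.
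\end{proof}

\begin{remark}
The choice $\ell=2$ already gives ratios approaching $55/219$. This is greater than $1/4$, and so greater than the previous record $2/9$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:genus}]
The signature of a surface bundle is divisible by 4 \cite{Meyer}. Suppose $E$ has fiber genus $f$, base genus $h$ and signature $4n>0$. Its pullback to an unramified $k$-fold cover of the base has signature $4kn$ and base genus $k(h-1)+1$. Therefore
\[
(f-1)G_f\leq\frac{(f-1)(h-1)}{n}=\frac{\chi(E)}{\sigma(E)}.
\]
Now apply Theorem \ref{thm:main}.
\end{proof}

\section{The Slopes of Kodaira Fibrations}\label{sec:kodaira}

We now turn to upper bounds. First we recall what we need about the Weil--Petersson metric. Then we prove an estimate for quadratic differentials, and finally we combine the two with the Schwarz lemma.

Give each smooth fiber $F$ its metric of curvature $-1$. Let $\Delta\geq0$ be the Laplacian, and put $\mathcal D=2(2+\Delta)^{-1}$. Let $t$ be a local coordinate on the locus $B^\circ$ of smooth fibers. The Kodaira--Spencer class of $\partial/\partial t$ has a harmonic representative $\mu$. Its pointwise norm $|\mu|$ is the hyperbolic norm of a holomorphic quadratic differential on $F$. Put
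\[
G=\int_F|\mu|^2\,dA.
\]

\begin{lemma}[\cite{Wolpert86,Wolpert90}]\label{lem:wolpert}
For a stable family $Y\to B$ we have
\[
\kappa(Y)=\frac1{2\pi^2}\int_{B^\circ}G\;i\,dt\wedge d\bar t.
\]
Wherever $G>0$, we have
\[
\frac{\partial^2\log G}{\partial t\,\partial\bar t}\geq\frac2G\int_F\mathcal D(|\mu|^2)\,|\mu|^2\,dA.
\]
\end{lemma}

The second statement is Wolpert's formula for the holomorphic sectional curvature, together with the fact that curvature decreases on holomorphic curves.

\subsection{An estimate for quadratic differentials}
The operator $\mathcal D$ is positive and fixes constants. This gives the next inequality with constant 1, which is what Liu uses. The improvement expresses the fact that the norm of a quadratic differential is never close to constant.

\begin{proposition}\label{prop:gap}
Let $F$ be a closed connected hyperbolic surface. Let $w$ be the squared pointwise norm of a holomorphic quadratic differential on $F$. Then
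\[
\int_F(\mathcal Dw)\,w\,dA\geq\frac{64}{63}\cdot\frac{1}{\operatorname{Area}(F)}\left(\int_Fw\,dA\right)^2.
\]
\end{proposition}

\begin{proof}
Write $F$ as a quotient of the upper half plane. A smooth function $\phi$ has \emph{weight} $k$ if it transforms under the deck group by the factor $\bigl((cz+d)/|cz+d|\bigr)^{2k}$. On functions of weight $k$, the Maass operators are
\[
R=2iy\,\partial_z+k,\qquad L=-2iy\,\partial_{\bar z}-k.
\]
They raise and lower the weight by one, and they obey the Leibniz rule. They also satisfy
\[
LR-RL=-2k,\qquad\overline{R\phi}=L\bar\phi,\qquad\langle R\phi,\psi\rangle=-\langle\phi,L\psi\rangle,
\]
and $LR=-\Delta$ in weight 0.

Two consequences follow by induction. If $\phi$ has weight $k$ and $L\phi=0$, then
\begin{equation}\label{eq:lowest}
LR^j\phi=-j(2k+j-1)R^{j-1}\phi,\qquad\|R^j\phi\|^2=j(2k+j-1)\|R^{j-1}\phi\|^2.
\end{equation}
In weight 0, we have
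\begin{equation}\label{eq:weightzero}
(-1)^jL^jR^j=\prod_{i=0}^{j-1}\bigl(\Delta+i(i+1)\bigr).
\end{equation}

If $Q(z)\,dz^2$ is our differential, then $a=y^2Q$ has weight 2, satisfies $La=0$, and has $|a|^2=w$. Put $a_j=R^ja$ and $A_j=\|a\,a_j\|^2$. We compute $A_0,\dots,A_3$ in two ways.

For the first computation, let $\rho$ be the spectral measure of $w$ with respect to $\Delta$. It gives each eigenvalue $\lambda$ the squared norm of the projection of $w$ to that eigenspace. Since $R\bar a=0$, we have $R^jw=\bar a\,a_j$, and so $A_j=\|R^jw\|^2$. By \eqref{eq:weightzero},
\begin{equation}\label{eq:moments}
\begin{aligned}
A_0&=\int d\rho,&A_1&=\int\lambda\,d\rho,\\
A_2&=\int\lambda(\lambda+2)\,d\rho,\qquad&A_3&=\int\lambda(\lambda+2)(\lambda+6)\,d\rho.
\end{aligned}
\end{equation}
These integrals converge because $w$ is smooth.

For the second computation, put
\[
u=a^2,\qquad v=5a_1^2-4a\,a_2.
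\]
These have weights 4 and 6. By \eqref{eq:lowest} we have $La_1=-4a$ and $La_2=-10a_1$, so $Lu=Lv=0$. The Leibniz rule gives
\begin{gather*}
Ru=2a\,a_1,\qquad R^2u=2a\,a_2+2a_1^2,\\
R^3u=2a\,a_3+6a_1a_2,\qquad Rv=6a_1a_2-4a\,a_3.
\end{gather*}
Solving these, we find
\[
a\,a_1=\tfrac12Ru,\qquad a\,a_2=\tfrac5{18}R^2u-\tfrac19v,\qquad a\,a_3=\tfrac16(R^3u-Rv).
\]
Since $Lv=0$, we have $v\perp R^2u$, and then \eqref{eq:lowest} gives $Rv\perp R^3u$. By \eqref{eq:lowest} again, the squared norms of $Ru$, $R^2u$ and $R^3u$ are $8A_0$, $144A_0$ and $4320A_0$, while $\|Rv\|^2=12\|v\|^2$. Therefore
\[
A_1=2A_0,\qquad A_2=\tfrac{100}{9}A_0+\tfrac1{81}\|v\|^2,\qquad A_3=120A_0+\tfrac13\|v\|^2.
\]
Eliminating $\|v\|^2$ gives $A_3-27A_2+90A_1=0$.

Comparing with \eqref{eq:moments}, we obtain the two bootstrap identities of \cite{Bonifacio,KMP}:
\begin{equation}\label{eq:bootstrap}
\int(\lambda-2)\,d\rho=0,\qquad\int\lambda(\lambda-3)(\lambda-16)\,d\rho=0.
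\end{equation}

Finally, clearing denominators verifies the identity
\[
\frac2{\lambda+2}=\frac{\lambda-2}{126}-\frac{\lambda(\lambda-3)(\lambda-16)}{14742}+\frac{(\lambda-16)^2(\lambda^2+15\lambda+117)}{14742\,(\lambda+2)}.
\]
Integrate it against $\rho$. The left side gives $\int_F(\mathcal Dw)w\,dA$. The first two terms on the right give zero, by \eqref{eq:bootstrap}. The last term is nonnegative for $\lambda\geq0$, and it equals $64/63$ at $\lambda=0$. Since $\rho(\{0\})=(\int_Fw\,dA)^2/\operatorname{Area}(F)$, the proposition follows.
\end{proof}

\subsection{Proof of the canonical class inequality}

\begin{proof}[Proof of Theorem \ref{thm:vojta}]
Teichm\"uller space is a bounded domain and the family is not isotrivial, so $B^\circ$ is hyperbolic. Write its hyperbolic area form as $i\,h\,dt\wedge d\bar t$. Then $\partial_t\partial_{\bar t}\log h=h$, and the total area is $2\pi(2b-2+s)$.

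Each smooth fiber has area $2\pi(2g-2)$. Apply Proposition \ref{prop:gap} to $w=|\mu|^2$, and combine it with Lemma \ref{lem:wolpert}. Wherever $G>0$, this gives
\[
\frac{\partial^2\log G}{\partial t\,\partial\bar t}\geq cG,\qquad c=\frac{64}{63}\cdot\frac1{\pi(2g-2)}.
\]
By the Ahlfors--Schwarz lemma, $cG\leq h$ on $B^\circ$. Hence
\[
\kappa(Y)\leq\frac{2\pi(2b-2+s)}{2\pi^2c}=\frac{63}{64}\,(2g-2)(2b-2+s).
\]
The family of Proposition \ref{prop:X} has $\kappa/e=5/6$, which proves the last statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lebrun}]
For a Kodaira fibration we have $s=\delta=0$. So \eqref{eq:chern} reads $c_2=e$ and $c_1^2=2e+\kappa$, and Theorem \ref{thm:vojta} gives $\kappa\leq\frac{63}{64}e$.
\end{proof}

\begin{remark}
Suppose a compact ball quotient is the total space of a stable family. Then $\kappa=(2g-2)(2b-2)+3\delta$, so Theorem \ref{thm:vojta} forces $s\geq(2b-2)/63$. Thus such a fibration has singular fibers in proportion to the genus of its base. For the Burau surface $X$ we have $s=(2b-2)/2$.
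\end{remark}

\section{Future Directions}\label{sec:future}

\subsection*{The optimal constants.}
The best constant in Theorem \ref{thm:vojta} lies between $5/6$ and $63/64$. Further bootstrap identities may lower the upper bound somewhat, but we see no way for them to reach $5/6$. We know of no stable family with $\kappa/e>5/6$, and of no surface bundle with slope above $17/6$. Are these the true bounds?

\subsection*{Holomorphic bundles.}
The caps used in Section \ref{sec:cap} are purely topological. For Kodaira fibrations, we can only say that the supremum of the slopes lies between $8/3$ and $3-1/64$. Whether it exceeds $8/3$ remains open.

\subsection*{Other sources of families.}
Sections \ref{sec:unwrap} and \ref{sec:cap} use $X$ only through the properties listed in Proposition \ref{prop:X}. Any stable family with a section and two singular fibers as in that proposition, and with a larger value of $\kappa/e$, would improve Theorem \ref{thm:main}. The fibers of $X$ are covers of a sphere with four cone points, so $X$ is a family over a Teichm\"uller curve. Curves in Thurston's orbifolds of higher dimension, which correspond to the Burau representation on more strands, are a natural place to look for other examples.

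\end{document}
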